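\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\om}{\omega}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Serre}{\mathsf{e}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}

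\begin{document}

\title{A Calabi--Yau Variety with Good Reduction at Every Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $X$ be a smooth proper scheme over $\Z$, of relative dimension $d>0$. Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin} proved that the Hodge numbers of $X_\C$ satisfy
$$
h^{i,j}=0 \qquad\text{if $i\ne j$ and $i+j\le3$.}
$$
Thus no abelian variety, K3 surface or Calabi--Yau threefold over $\Q$ has good reduction everywhere. Schr\"oer \cite{Schroer} has since excluded Enriques surfaces. These results leave open whether the canonical bundle of $X$ can be trivial when $d\ge4$. We show that it can.

\begin{theorem*}
There is a smooth proper scheme $X$ over $\Z$, of relative dimension $11$, with simply connected geometric fibres, such that $\om_{X/\Z}\cong\CO_X$. Its Hodge numbers and point counts are
\begin{equation} \label{main}
\sum_{i,j} h^{i,j}(X_\C)\,u^iv^j = P(uv)+u^{11}+v^{11} , \qquad |X(\F_p)| = P(p)-\tau(p) ,
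\end{equation}
where $\tau$ is Ramanujan's function and
\begin{multline*}
P(q) = (1+q^{11}) + 56(q+q^{10}) + 1849(q^2+q^9) \\
+ 34475(q^3+q^8) + 288465(q^4+q^7) + 885787(q^5+q^6) .
\end{multline*}
\end{theorem*}

In particular $h^{i,0}=0$ for $0<i<11$, and $h^{10,1}=0$, so $X_\Q$ is a rigid Calabi--Yau variety in the strict sense.%
\footnote{The dimension should be the least possible. Chenevier and Lannes \cite{CL} show that $11$ is the smallest positive motivic weight of an algebraic cuspidal representation of level one. Granting Langlands's conjectures, a smooth proper scheme over $\Z$ therefore has $h^{i,0}=0$ for $0<i<11$.}
The scheme $X$ is not projective (Proposition \ref{nonproj}), and we do not know whether there is a projective example.

The construction is modular: $X$ classifies reduced, connected, local complete intersection curves with trivial dualizing sheaf, carrying eleven smooth marked points. The points must meet every component. They may collide, provided that at least five of them remain distinct.

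The birational class of $X$ is familiar. The cusp form $\Delta$ defines a holomorphic $11$-form on $\Mbar_{1,11}$, whose Kodaira dimension is $0$ (Bini and Fontanari \cite{BF}). Paranjape and Ramakrishnan \cite{PR}, who allow singularities, associate a Calabi--Yau variety of dimension $11$ to $\Delta$. The difficulty is to remove the automorphisms of the curves, which are wild in characteristics $2$ and $3$, while keeping the space smooth and its canonical bundle trivial.

The moduli problem which does this comes from Smyth \cite{Smyth}: over $\Z[1/6]$, it is his stack of $(m,\mathcal{A})$-stable curves, with $m=4$ and all weights equal to $1/11$. He inverts $6$ on account of the extra vector fields on cuspidal curves. Lekili and Polishchuk \cite{LP} have extended another of his spaces to $\Z$, that of $(n-1)$-stable curves with $n$ distinct points; it is singular when $n\ge7$.

In Part 1, we prove that our moduli problem is represented by a smooth proper scheme $X_n$ over $\Z$, for any number $n\ge5$ of points. In Part 2, we find its canonical bundle, and calculate the cohomology of $X=X_{11}$.

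\part{The moduli space}

\section{Minimal curves}

\subsection{Classification}

Let $k$ be an algebraically closed field, of any characteristic.

\begin{definition}
A minimal curve over $k$ is a reduced, connected, projective curve $C$ whose dualizing sheaf $\om_C$ is trivial.
\end{definition}

An $l$-gon is a cycle of $l\ge1$ rational curves, joined at nodes. Let $Z_l$ be the curve obtained from $l\ge1$ projective lines, with coordinates $z_a=1/t_a$, by joining their points at infinity into a single point with complete local ring
\begin{equation} \label{fold}
\Bigl\{ (f_a)\in\prod_{a=1}^l k[[t_a]] \Bigm| f_1(0)=\dots=f_l(0) ,\ \sum_{a=1}^l f_a'(0)=0 \Bigr\} .
\end{equation}
This is the elliptic $l$-fold point; for $l=1$ and $l=2$, it is a cusp and a tacnode. The following lemma is due to Smyth \cite{Smyth}. We give a proof, to make clear that it holds in every characteristic.

\begin{lemma} \label{list}
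The minimal curves are the smooth curves of genus $1$, the $l$-gons, and the curves $Z_l$. On each component of the normalization, a generator of $\om_C$ has respectively no pole, two simple poles, or one double pole. All of these curves are local complete intersections, except for $Z_l$ with $l\ge5$.
\end{lemma}
\begin{proof}
At a point $x$, the sheaf $\om_C$ consists of the meromorphic forms $\eta$ on the normalization such that the residues of $f\eta$ above $x$ have sum zero for all $f\in\CO_x$. It follows that the listed curves are minimal; on $Z_l$, a generator is $(dz_a)$.

Conversely, let $C$ be minimal and singular, and let $\om$ generate $\om_C$. On the normalization, $\om$ has no zeroes, and its polar divisor is the conductor $\mathfrak{c}$. Hence each component is rational, and carries either two simple poles or one double pole. In the second case, we may write $\om=dz_a$.

Suppose that a singular point $x$ has $r$ branches with a simple pole and $s$ with a double pole. Since $C$ is Gorenstein, $\dim\CO_x/\mathfrak{c}=r/2+s$. The derivatives $f_a'(0)$ along the latter branches embed $\mathfrak{m}_x/\mathfrak{c}$ in $k^s$, and the residue condition says that they have sum zero. If $s=0$, then $r=2$, and $x$ is a node. If $s>0$, then $r/2+s-1\le s-1$, so $r=0$ and the complete local ring is \eqref{fold}. The components through such a point contain no other singular point, so $C=Z_s$. If all singular points are nodes, $C$ is a polygon.

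The singularity of $Z_l$ is planar for $l\le3$. For $l=4$, it is the cone over four general points in $\PP^2$, an intersection of two quadrics. For $l\ge5$, it has embedding dimension $l-1$ and multiplicity $l<2^{l-2}$, so it is not a complete intersection.
\end{proof}

\subsection{Families}

\begin{definition}
Let $\CG_n$ be the stack over $\Z$ of flat, proper, finitely presented families $f:C\to S$, with sections $p_1,\dots,p_n$ of the smooth locus, such that every geometric fibre is a minimal curve which is a local complete intersection and has a marked point on each component. For $n\ge5$, let $X_n\subset\CG_n$ be the open substack on which at least five of the marked points are distinct.
\end{definition}

The stack of reduced local complete intersection curves is algebraic and smooth over $\Z$, and smooth curves are dense in each of its fibres \cite[Moduli of Curves]{Stacks}. On the open substack of connected curves of arithmetic genus $1$, the sheaf $\lambda=f_*\om_{C/S}$ is a line bundle, compatible with base change. A fibre is minimal exactly when $f^*\lambda\to\om_{C/S}$ is an isomorphism along it, which is an open condition. The marked points meet every component exactly when $\sum_i p_i$ is ample, which is also an open condition.

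Thus $\CG_n$ is a smooth algebraic stack over $\Z$, and it is of finite type by Lemma \ref{list}. Since $\CM_{1,n}$ is dense in every fibre, the geometric fibres of $\CG_n$ and $X_n$ are irreducible of dimension $n$.

\subsection{Automorphisms}

The number five is chosen so that the following proposition holds.

\begin{proposition} \label{aut}
Every geometric point of $X_n$ has trivial automorphism group scheme. Consequently, $X_n$ is an algebraic space.
\end{proposition}
\begin{proof}
Let $\sigma$ be an automorphism of $C$ fixing the marked points, and let $\xi$ be a derivation of $\CO_C$ vanishing at them. We must show that $\sigma=1$ and $\xi=0$. Note that $\sigma$ preserves every component.

If $C$ is smooth, then $\xi=0$. Take $p_1$ as origin. If $\sigma\ne1$, it has at most $\deg(1-\sigma)\le4$ fixed points, which is too few.

If $C$ is an $l$-gon, $\xi$ lifts to a vector field on the normalization vanishing above the nodes. This field has three zeroes on each component, so $\xi=0$. For the same reason, $\sigma=1$ if it preserves the orientation of the cycle. Otherwise $l\le2$, and $\sigma$ has the form $z\mapsto c/z$ on each component, with at most four smooth fixed points in all.

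Now let $C=Z_l$, where $l\le4$. Since $\sigma$ multiplies $(dz_a)$ by a scalar $u$, it has the form $z_a\mapsto uz_a+b_a$. If $u\ne1$, it has only $l$ smooth fixed points. Thus $u=1$, and each $b_a$ vanishes because each component is marked.

On the smooth locus of $Z_l$, we have $\xi=g_a(z_a)\,\partial/\partial z_a$ for polynomials $g_a$, so that $\xi(t_a)=-g_at_a^2$. If $l=1$, the functions
$$
\xi(t^2)=-2gt^3 \quad\text{and}\quad \xi(t^3)=-3gt^4
$$
are regular at the cusp. One of $2$ and $3$ is invertible, so $\deg g\le4$. Since $g$ has five zeroes, it vanishes.

If $l\ge2$ and $a\ne b$, the element $\xi(t_a-t_b)=-g_at_a^2+g_bt_b^2$ lies in the ring \eqref{fold}. This shows that $g_a=\alpha_az_a^2+\beta z_a+\gamma_a$, with $\beta$ independent of $a$. It also shows that $\alpha_1=-\alpha_2$ if $l=2$, and that all $\alpha_a$ vanish if $l\ge3$. Hence either all of the $g_a$ are constant, or none is and they have at most four zeroes between them. The second case is excluded. In the first, $\xi=0$ because each component is marked.

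The last assertion follows from Theorem 2.2.5 of Conrad \cite{Conrad}.
\end{proof}

\section{Properness}

Smyth finds limits in his spaces by blowing up the marked points and then contracting. We follow the same plan, using N\'eron models to keep track of the possible outcomes.

\subsection{Models over a discrete valuation ring}

Let $R$ be a complete discrete valuation ring, with uniformizer $\pi$, fraction field $K$ and algebraically closed residue field. Let $(E,p_1,\dots,p_n)\in\CM_{1,n}(K)$, and assume that the elliptic curve $(E,p_1)$ has semistable reduction. The special fibre of its minimal regular model $Y_0$ is smooth or a polygon. The smooth locus of $Y_0$ is the N\'eron model; let $\om_0$ be a N\'eron differential.

Define $Y_{d+1}$ to be the blow-up of $Y_d$ at the points where the sections $p_i$ meet the special fibre, and let $k(d)$ be the number of these points. The function $k(d)$ is non-decreasing, and equals $n$ for large $d$.

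Let $N_d$ be the smooth locus of $Y_d$, with those components of the special fibre removed which meet no section $p_i$. For $d\ge1$, the special fibre of $N_d$ is a disjoint union of $k(d-1)$ affine lines. Passing from $N_d$ to $N_{d+1}$ replaces a local equation $t$ of $p_i$ by $t/\pi$. Hence $\pi^{-d}\om_0$ generates $\Omega^1_{N_d/R}$.

\begin{lemma} \label{depth}
Let $\CC\in\CG_n(R)$ have generic fibre $(E,p_1,\dots,p_n)$. For some $d\ge0$, the identity of $E$ extends to an open immersion $\CC^\sm\to N_d$ with finite complement. The integer $d$ determines $\CC$.
\end{lemma}
\begin{proof}
The N\'eron mapping property extends the identity of $E$ to a morphism from $\CC^\sm$ to the N\'eron model. Its image lies in $N_0$, since each component of the special fibre of $\CC$ is marked. The line bundle $\om_{\CC/R}$ is trivial, and $\om_0$ is regular on $\CC^\sm$. Thus $\pi^{-d}\om_0$ generates $\om_{\CC/R}$ for some $d\ge0$.

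Suppose that the identity of $E$ extends to $\phi:\CC^\sm\to N_e$, where $e<d$. Let $s$ and $t$ be local equations of the section $p_i$ in $\CC$ and in $N_e$. Since $\phi$ is an isomorphism on generic fibres, $\phi^*t$ is a unit times $\pi^ms$, for some $m$. Comparing the generators $\pi^{-e}\om_0$ and $\pi^{-d}\om_0$ along $p_i$ gives $m=d-e>0$. Hence $\phi$ contracts each component of the special fibre to a marked point. The special fibre is reduced, so the ideal of the centre of the next blow-up pulls back to $(\pi)$, and $\phi$ lifts to $N_{e+1}$.

By induction, we obtain a morphism $\CC^\sm\to N_d$. It pulls back a generator of $\Omega^1$ to a generator, so it is \'etale. Being birational and separated, it is an open immersion. Its image contains the marked points, and therefore meets every component of the special fibre of $N_d$.

Finally, $\CC$ is normal and $D=\sum_ip_i$ is ample. Since sections of line bundles extend across finite sets of closed points,
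$$
\CC = \Proj \bigoplus_{m\ge0} H^0(N_d,\CO(mD)) . \qedhere
$$
\end{proof}

\subsection{The valuative criterion}

\begin{proposition} \label{proper}
The algebraic space $X_n$ is proper over $\Z$.
\end{proposition}
\begin{proof}
In the valuative criteria, it suffices to consider generic points lying in the dense open subspace $\CM_{1,n}$, and we may extend the valuation ring \cite[Limits of Algebraic Spaces]{Stacks}. We are thus in the situation above, and must show that $(E,p_1,\dots,p_n)$ has exactly one model in $X_n(R)$.

Suppose that $\CC$ and $\CC'$ are two such models, with integers $d<d'$. The special fibre of $\CC$ has $k(d)\ge5$ distinct marked points. That of $\CC'$ therefore has $k(d'-1)\ge5$ components. On each of them, a generator of the dualizing sheaf is a nowhere vanishing form on an affine line of $N_{d'}$, and so has a double pole. By Lemma \ref{list}, this fibre is $Z_l$ with $l\ge5$, which is not allowed. Hence $d=d'$, and uniqueness follows from Lemma \ref{depth}.

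For existence, let $d$ be the least integer such that $k(d)\ge5$. By Theorem 6.7/1 of \cite{BLR}, we may contract the components of the special fibre of $Y_d$ which meet no section $p_i$. The result is a normal projective model $\CC$, containing $N_d$ as the complement of a finite set. Its special fibre is connected. It is also reduced, being generically reduced and Cohen--Macaulay.

The sheaf $\om_{\CC/R}$ is reflexive, and is freely generated on $N_d$ by $\pi^{-d}\om_0$, so it is trivial. Thus the special fibre is a minimal curve. If $d=0$, the generator has no double pole, and this curve is smooth or a polygon. If $d>0$, it has $k(d-1)\le4$ components. In either case, it is a local complete intersection. Its marked points are smooth, they meet every component, and $k(d)\ge5$ of them are distinct. Hence $\CC\in X_n(R)$.
\end{proof}

\section{Coordinates}

We now construct enough functions on $X_n$ to show that it is a scheme. The functions $h_{ab}$ in the proof are those used by Lekili and Polishchuk \cite{LP}.

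\begin{theorem} \label{scheme}
For $n\ge5$, $X_n$ is a smooth proper scheme over $\Z$.
\end{theorem}
\begin{proof}
Given $x\in X_n$, we will find an open neighbourhood $U$ such that $U\to\Spec\Gamma(U,\CO_U)$ has finite fibres. This suffices, because an algebraic space which is separated and quasi-finite over a scheme is a scheme \cite{Knutson}.

Choose $I\subset\{1,\dots,n\}$ so that the $p_a$, $a\in I$, list the distinct marked points at $x$ without repetition. Over some neighbourhood $U$ of $x$, these sections are disjoint and meet every component. Let $\om$ be a local generator of $\lambda$.

By duality, $H^1(C,\CO(p))=0$ for each smooth point $p$ of a minimal curve. For distinct $a,b\in I$, fix a third index $c(a,b)\in I$. There is then a unique function $h_{ab}$ on the universal curve, with simple poles along $p_a$ and $p_b$ and no others, such that
$$
\Res_{p_a} h_{ab}\,\om = 1 , \qquad h_{ab}(p_{c(a,b)})=0 .
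$$
For each $a$, choose one $b$, and put $u_a=1/h_{ab}$. This is a coordinate along $p_a$. Expand every function $h_{ab}$ in every coordinate $u_c$. Rescaling $\om$ shows that the coefficient of $u_c^m$ defines a section of $\lambda^{m+1}$ over $U$.

If $j\notin I$ and $p_j=p_a$ at $x$, shrink $U$ so that $u_a$ is regular along $p_j$, with non-zero differential. Then $u_a(p_j)$ defines a section of $\lambda^{-1}$. Let $\Sigma$ be the collection of all of these sections.

At a geometric point of $U$, the functions $h_{ab}$ generate the coordinate ring of the affine curve $C\setminus\{p_a\mid a\in I\}$. Indeed, together with $1$ they span the functions with at most simple poles. For $m\ge2$ and distinct $a$, $b$, $c$, the product $h_{ab}^{m-1}h_{ac}$ has a pole of order $m$ at $p_a$ and poles of lower order elsewhere, so we may argue by induction on the highest order of a pole. This ring embeds in $\prod_ak((u_a))$, since the $p_a$ meet every component. Hence the values of $\Sigma$ determine $C$ and the points $p_a$, and leave finitely many choices for each remaining point $p_j$.

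Some $\sigma\in\Sigma$, belonging to a positive power of $\lambda$, is non-zero at $x$. Otherwise, each $h_{ab}$ would be a linear combination of $u_a^{-1}$ and $u_b^{-1}$, and rescaling all of the $u_a$ would give non-trivial automorphisms, contrary to Proposition \ref{aut}. Shrink $U$ so that $\sigma$ is invertible. The monomials of weight zero in $\Sigma$ and $\sigma^{-1}$ are now functions on $U$, and they determine the values of $\Sigma$ up to a rescaling of $\om$. Thus $U\to\Spec\Gamma(U,\CO_U)$ has finite fibres.
\end{proof}

\part{The geometry of $X_{11}$}

\section{The canonical bundle and the fundamental group}

Let $X_n^\circ\subset X_n$ be the open set on which the curve is smooth or a $1$-gon. In any characteristic, configurations of $n$ points on an $l$-gon depend on $n-l$ parameters. On $Z_l$, they depend on $n-l-1$ parameters, because of the automorphisms $z_a\mapsto uz_a+b_a$. Thus the complement of $X_n^\circ$ has codimension at least $2$.

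\begin{proposition} \label{canonical}
$\om_{X_n/\Z}\cong\lambda^{n-11}$
\end{proposition}
\begin{proof}
Since $X_n$ is regular, it is enough to give the isomorphism on $X_n^\circ$. There, $(C,p_1)$ is a stable curve. Hence $X_n^\circ$ is open in the $(n-1)$-fold fibre power of the smooth locus of the universal curve over $\Mbar_{1,1}$, and its relative canonical bundle over $\Mbar_{1,1}$ is $\lambda^{n-1}$.

Over $\Z$, the Kodaira--Spencer map and the discriminant give isomorphisms
$$
\Omega^1_{\Mbar_{1,1}/\Z}(\infty)\cong\lambda^2 \quad\text{and}\quad \CO(\infty)\cong\lambda^{12}
$$
(Deligne and Rapoport \cite{DR}). Thus $\Omega^1_{\Mbar_{1,1}/\Z}\cong\lambda^{-10}$, and the result follows.
\end{proof}

In particular, $X=X_{11}$ has trivial canonical bundle.

\begin{proposition} \label{pi1}
The manifold $X_n(\C)$ and the geometric fibres of $X_n$ are simply connected.
\end{proposition}
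\begin{proof}
The fundamental group of the dense open set $\CM_{1,n}(\C)$ surjects onto that of $X_n(\C)$. It is the pure mapping class group of a torus with $n$ punctures, which is generated by Dehn twists about non-separating curves \cite[Chapter 4]{FM}. Each such twist is conjugate to a small loop around the divisor of $1$-gons, and so is trivial in $X_n(\C)$. The assertion in characteristic $p$ follows, since specialization of the \'etale fundamental group is surjective in a smooth proper family.
\end{proof}

\section{The Hodge polynomial}

In this section, we work over $\C$. Let $\Serre(Y)$ be the Serre characteristic of $Y$: the alternating sum of the groups $H^i_c(Y,\Q)$, in the Grothendieck group of mixed Hodge structures. For a separated Deligne--Mumford stack, we use the coarse space.

Since $X$ is smooth and proper, its cohomology is pure, and its Hodge--de Rham spectral sequence degenerates \cite{Deligne:Lefschetz}. Hence $\Serre(X)$ determines the numbers $h^{i,j}$. We compute it from a stratification and the cohomology of local systems, as Getzler does for moduli spaces of stable curves of genus $1$ and $2$ \cite{G1,G2}.

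Write $q=\Serre(\mathbb{A}^1)$ and $[m]=1+q+\dots+q^m$, with $[m]=0$ for $m<0$. Let $S(n,l)$ be the number of partitions of $\{1,\dots,n\}$ into $l$ blocks.

\subsection{Nodal curves}

Let $\CH_n\subset\CG_n$ be the locus of smooth curves and polygons. This is Hassett's space of weighted stable curves \cite{Hassett}, with all weights equal to $1/n$.

The locus of smooth curves is the $(n-1)$-fold fibre power of the universal curve over $\CM_{1,1}$. Let $\VV_k$ be the $k$th symmetric power of the standard local system on $\CM_{1,1}$. By the Leray spectral sequence, this locus contributes $\sum_km_k\,\Serre(\CM_{1,1},\VV_k)$, where $(1-\VV_1+q)^{n-1}=\sum_km_k\VV_k$. Odd values of $k$ contribute nothing. For even $k$, comparison of characters gives
$$
m_k = \sum_j \left\{ \binom{n-1}{j}\binom{n-1}{j+k} - \binom{n-1}{j-1}\binom{n-1}{j+k+1} \right\} q^j .
$$
By the Eichler--Shimura isomorphism (see \cite{G1}),
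$$
\Serre(\CM_{1,1},\VV_k) = \begin{cases} q , & k=0 , \\ -1 , & k=2,4,6,8 , \\ -1-\mathsf{S} , & k=10 , \end{cases}
$$
where $\mathsf{S}$ is the Hodge structure of rank $2$ attached to $\Delta$, of type $\{(11,0),(0,11)\}$.

A stratum of $l$-gons is specified by a partition of the marked points into $l$ blocks, and a cyclic order on the blocks up to reversal. If $l\ge3$, it is a torus $\GG_m^{n-l}$. If $l\le2$, it is the quotient of this torus by inversion, which acts by $-1$ on $H^1_c(\GG_m)$. We obtain
\begin{multline} \label{H}
\Serre(\CH_n) = \sum_k m_k\,\Serre(\CM_{1,1},\VV_k) \\
+ \frac12\sum_{l=1}^n (l-1)!\,S(n,l)(q-1)^{n-l} + \frac12\sum_{l=1}^2 S(n,l)(q+1)^{n-l} .
\end{multline}
The first four cases are
\begin{equation} \label{small}
\begin{aligned}
\Serre(\CH_1) &= 1+q , & \Serre(\CH_3) &= 1+4q+4q^2+q^3 , \\
\Serre(\CH_2) &= 1+2q+q^2 , \qquad & \Serre(\CH_4) &= 1+7q+13q^2+7q^3+q^4 .
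\end{aligned}
\end{equation}

\subsection{The curves $Z_l$}

\begin{lemma} \label{exchange}
$$
\Serre(X_n) = \Serre(\CH_n) + \sum_{l=1}^4 S(n,l)\bigl( [n-l-1]-[l] \bigr)
$$
\end{lemma}
\begin{proof}
For any $n\ge1$, let $\CB_n\subset\CG_n$ be the locus on which the curve is some $Z_l$ and has more than $l$ distinct marked points. Fix the partition of the points among the components of $Z_l$. Modulo translations, the configurations form a vector space of dimension $n-l$, whose origin is the configuration with just $l$ distinct points. Dividing by the common rescaling, we obtain a stratum $\PP^{n-l-1}$ of $\CB_n$.

Let $c_k$ be the sum of the Serre characteristics of the loci in $\CH_k$ and $\CB_k$ on which all $k$ points are distinct. Sorting the points of $\CH_n$ and $\CB_n$ according to which marked points coincide, we find
$$
\Serre(\CH_n) + \sum_{l=1}^4 S(n,l)[n-l-1] = \sum_{k=1}^n S(n,k)\,c_k .
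$$
Taking $n=1,2,3,4$ in turn and using \eqref{small}, we get $c_k=[k]$ for $k\le4$. The terms with $k\ge5$ add up to $\Serre(X_n)$.
\end{proof}

\subsection{The case $n=11$}

Here $m_{10}=1$, so $\Serre(X)+\mathsf{S}$ is a polynomial in $q$. In the following table, the first two rows are the coefficients of the two lines of \eqref{H}, and the third row comes from the sum in Lemma \ref{exchange}.
$$
\begin{array}{l|rrrrrrr}
& q^{11} & q^{10} & q^9 & q^8 & q^7 & q^6 & q^5 \\ \hline
\text{smooth curves} & 1 & 55 & 825 & 4905 & 12870 & 12264 & -9240 \\
\text{polygons} & 0 & 1 & 1023 & 28546 & 246070 & 698248 & 719752 \\
\text{Lemma \ref{exchange}} & 0 & 0 & 1 & 1024 & 29525 & 175275 & 175275 \\ \hline
\text{total} & 1 & 56 & 1849 & 34475 & 288465 & 885787 & 885787
\end{array}
$$
Poincar\'e duality supplies the remaining coefficients, and we conclude that $\Serre(X)=P(q)-\mathsf{S}$. This is the first formula of \eqref{main}.

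All of the strata are defined over $\Q$. The calculation therefore also holds in the Grothendieck group of $\ell$-adic Galois representations, with $\mathsf{S}$ replaced by the representation which Deligne attaches to $\Delta$ \cite{Deligne:Modular}. Since $X$ has good reduction at every prime $p$, the trace formula, for any $\ell\ne p$, gives the second formula of \eqref{main}. Together with Theorem \ref{scheme} and Propositions \ref{canonical} and \ref{pi1}, this proves the theorem of the introduction.

There is an independent check on these numbers. Libgober and Wood \cite{LW} show that on a compact complex manifold of dimension $d$, with $c_1=0$ and Euler characteristic $\chi$,
$$
\sum_{i,j}(-1)^{i+j}h^{i,j}\Bigl(i-\frac d2\Bigr)^2 = \frac{d\,\chi}{12} .
$$
For $X$, we have $\chi=2421264$, and both sides equal $2219492$.

\section{Divisors}

\begin{proposition} \label{nonproj}
The variety $X_\C$ is not projective.
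\end{proposition}
\begin{proof}
Let $D_{ij}\cong X_{10}$ be the divisor on which $p_i=p_j$, and put $D=\sum_{i<j}D_{ij}$. The only other divisor in the complement of $\CM_{1,11}$ is the closure of the locus of $1$-gons, whose class is $12\lambda$. Since $\Pic(\CM_{1,11})\otimes\Q=0$ \cite{AC}, the classes $\lambda$ and $D_{ij}$ span $\Pic(X_\C)\otimes\Q$. If $X_\C$ were projective, averaging over the symmetric group would give an ample class $aD+b\lambda$. We restrict it to three subvarieties.

First, fix ten distinct points on a smooth curve, and let the last point move. On this family, $\lambda$ has degree $0$ and $D$ has degree $10$. Hence $a>0$.

Next, embed $X_5$ in $X$ by repeating one marked point seven times. The class $D_{ij}$ restricts to $-\lambda$ for the $21$ pairs which coincide, and to $0$ for the others. The modular forms $c_4^3$ and $\Delta$ extend from $X_5^\circ$ to sections of $\lambda^{12}$ on $X_5$. Thus $\lambda$ has positive degree on the closure of any curve in $\CM_{1,5}$ with non-constant $j$-invariant. Hence $b>21a$.

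Finally, take the stratum $\PP^6$ on which the curve is $Z_4$, with $3$, $3$, $3$ and $2$ points on its components. If $p_i$ and $p_j$ lie on the same component, the difference of their coordinates is a linear form which cuts out $D_{ij}$, and is a section of $\lambda^{-1}$. There are ten such pairs, so $D$ and $\lambda$ have degrees $10$ and $-1$. Hence $10a>b$, which contradicts the first two inequalities.
\end{proof}

\end{document}
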